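# The coarse Baum–Connes conjecture for products of relatively hyperbolic groups: an exact criterion and a finitely presented counterexample

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A proper metric space $X$ *satisfies CBC* if the coarse assembly map $\mu_X\colon KX_*(X)\to K_*(C^*X)$ is an isomorphism. Groups are finitely generated and carry word metrics. As in [FO2], the peripheral subgroups of a relatively hyperbolic group form a finite family of infinite, finitely generated subgroups of infinite index.

### Previous results

Fukaya and Oguni [FO2] proved CBC for products of hyperbolic, CAT(0), polycyclic and relatively hyperbolic groups. They assume that each peripheral subgroup $P$ is a product of groups of the first three kinds and has a finite model for $\underline EP$. The strongest related results I know are the following.

* A relatively hyperbolic group satisfies CBC if its peripheral subgroups satisfy CBC and have finite models for $\underline EP$ [FO1]. Proper coarsely convex spaces satisfy CBC [FO3].
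* Zhang's conjecture with filtered coefficients implies CBC and is closed under products. It holds for coarsely convex groups and for groups that coarsely embed in Hilbert space. It passes to relatively hyperbolic groups whose peripheral subgroups have finite-dimensional models for $\underline EP$ [Zh].
* Deng and Toyota showed that a twisted conjecture, with all stable coarse algebras as coefficients, holds for a relatively hyperbolic group exactly when it holds for the peripheral subgroups [DT1]. They also showed that a quantitative conjecture passes to free products [DT2].

For CBC itself, these results give only sufficient conditions.

CBC fails for certain expanders [HLS, WY]. The preprints [OA] give counterexamples to coarse injectivity for unions of finite graphs, and to the equivariant Baum–Connes conjecture. Whether every finitely generated group satisfies CBC is recorded as open in [FO2], and I know of no later solution.

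### New results

Call a metric space $Y$ of bounded geometry **stable** if $Y\times F_2$ satisfies CBC, where $F_2$ is the free group of rank two. A point is stable, and stable spaces satisfy CBC (Lemma 3.3).

**Theorem A.** *Let $G$ be hyperbolic relative to $P_1,\dots,P_k$, and let $Y$ be stable. The following are equivalent.*

1. *$G\times Y$ satisfies CBC.*
2. *$G\times Y$ is stable.*
3. *Every $P_i\times Y$ is stable.*

*In particular, $G$ satisfies CBC if and only if every $P_i\times F_2$ does.*

The criterion involves no classifying spaces and no coefficients. Since it is also necessary, it cannot be weakened.

**Theorem B.** *Let $\mathcal B$ be a class of groups all of whose finite products are stable. Let $\widehat{\mathcal B}$ be the smallest class that contains $\mathcal B$, is closed under finite products, and contains every group hyperbolic relative to members of $\widehat{\mathcal B}$. Then every group in $\widehat{\mathcal B}$ is stable, and so satisfies CBC.*

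*One may take $\mathcal B$ to consist of all CAT(0) groups and all groups that coarsely embed in Hilbert space. One may also take all groups satisfying Zhang's conjecture with filtered coefficients.*

Hyperbolic and polycyclic groups coarsely embed in Hilbert space. So Theorem B contains the main theorem of [FO2], removes its finiteness hypothesis, and allows the two constructions to be iterated. For example, a factor may be any group hyperbolic relative to $C\times(\mathbb Z\wr\mathbb Z)$ with $C$ a CAT(0) group. This peripheral subgroup has no finite-dimensional $\underline EP$, and to my knowledge the hypothesis of [DT1] is not known for it.

The next theorem shows that the criterion can fail. A group is *lacunary hyperbolic* if one of its asymptotic cones is an $\mathbb R$-tree [OOS]. A *large girth expander* is a sequence of finite connected graphs of bounded degree such that all degrees are at least $3$, the girths tend to infinity, and the Laplacians have spectrum in $\{0\}\cup[c,\infty)$ for a fixed $c>0$.

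**Theorem C.** *Let $\Gamma$ be a lacunary hyperbolic group whose Cayley graph contains the graphs of a large girth expander as isometrically embedded subgraphs. Then $\mu_\Gamma\colon KX_0(\Gamma)\to K_0(C^*|\Gamma|)$ is not surjective, even rationally. Here $C^*|\Gamma|$ is the Roe algebra.*

Suitable groups of Osajda satisfy these hypotheses.

**Corollary D.** *There is a finitely presented relatively hyperbolic group that does not satisfy CBC.*

I do not decide whether CBC implies stability for all groups. In particular, the question in [FO2] of whether CBC passes to arbitrary products is not settled here.

## 2. Obstruction groups and excision

A *space* is a countable set with a metric, possibly taking the value $\infty$, in which distinct points have distance at least $1$ and balls of finite radius are finite. It is *ordinary* if all distances are finite. Other proper metric spaces are replaced by nets. Coarse maps are bornologous and finite-to-one.

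Products carry the $\ell^1$ metric, and $N_r(A)$ is the closed $r$-neighbourhood of $A$. In a *separated union* $\bigsqcup X_i$, different pieces are at infinite distance. Let $D$ be the separated union of countably infinitely many points.

Let $\operatorname{Rips}_d(X)$ be the set of probability measures on $X$ whose supports have diameter at most $d$, with the Wasserstein metric $W_1$. This is the Rips complex with a proper metric, and it contains $X$ isometrically as a $d$-dense subset. Let $Z_d(X)$ be its set of rational points, and fix a separable infinite-dimensional Hilbert space $\mathcal H$.

Yu's obstruction algebra $L_d(X)$ is the norm closure of the algebra of bounded, uniformly continuous functions
$$a\colon[0,\infty)\to B(\ell^2(Z_d(X),\mathcal H))$$
such that $a(0)=0$, each $a(t)$ is locally compact, and the propagation of $a(t)$ is bounded and tends to $0$. Put
$$O_*(X)=\varinjlim_d K_*(L_d(X)).$$

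A coarse map $f$ induces simplicial maps of Rips complexes. It acts on $O_*$ through conjugation by the isometry
$$V_f(\delta_z\otimes\xi)=\delta_{f(z)}\otimes v_z\xi,$$
where the $v_z$ are isometries of $\mathcal H$ whose ranges are orthogonal along each fibre of $f$. The choice of the $v_z$ does not affect the map on $K$-theory. The functor $O_*$ takes finite separated unions to direct sums.

We use two standard facts about ordinary spaces. First, the localization algebra computes $K$-homology, and evaluation at $0$ is the assembly map [Y1, QR]. This gives a natural exact sequence
$$\cdots\to O_*(X)\to KX_*(X)\xrightarrow{\mu_X}K_*(C^*X)\to O_{*-1}(X)\to\cdots.\tag{2.1}$$
Thus $X$ satisfies CBC if and only if $O_*(X)=0$.

Second, $KX_*(X)$ and $K_*(C^*X)$ are invariant under coarse homotopy [FO2, §6]. A coarse homotopy is a coarse map defined on $\{(x,t)\in X\times\mathbb N:t\le T_x\}$, where $x\mapsto T_x$ is bornologous.

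### Big families

A *big family* on $X$ (compare [BE]) is a nonempty collection $\mathcal F$ of subsets that is closed under subsets, finite unions and the operations $N_r$. Write $\langle A\rangle$ for the big family generated by $A$, and $\mathcal F\vee\mathcal G$ for the one generated by $\mathcal F$ and $\mathcal G$.

For $A\subset X$, let $\chi_A$ be the projection onto $\ell^2(Z_d(A),\mathcal H)$. Then $L_d(A)=\chi_AL_d(X)\chi_A$. Multiplication by an element of propagation at most $r$ takes $L_d(A)$ into $L_d(N_{r+d}A)$. Hence
$$I_d(\mathcal F)=\overline{\bigcup_{A\in\mathcal F}L_d(A)}$$
is an ideal. The groups
$$O_*(\mathcal F)=\varinjlim_{A\in\mathcal F}O_*(A),\qquad O_*(X,\mathcal F)=\varinjlim_dK_*\bigl(L_d(X)/I_d(\mathcal F)\bigr)$$
therefore fit into a long exact sequence with $O_*(X)$.

The intersection of two ideals is their product, and $\chi_A\chi_B=\chi_{A\cap B}$. So $I_d(\mathcal F)\cap I_d(\mathcal G)=I_d(\mathcal F\cap\mathcal G)$. A simplex in $A\cup B$ lies in $N_dA$ or in $B$, so $I_d(\mathcal F)+I_d(\mathcal G)=I_d(\mathcal F\vee\mathcal G)$. We obtain the Mayer–Vietoris sequence
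$$\cdots\to O_*(\mathcal F\cap\mathcal G)\to O_*(\mathcal F)\oplus O_*(\mathcal G)\to O_*(\mathcal F\vee\mathcal G)\to\cdots.\tag{2.2}$$

**Lemma 2.1 (excision).** *Let $f\colon X'\to X$ be a $1$-Lipschitz coarse map and $\mathcal F$ a big family on $X$. Put $\mathcal F'=\{B\subset X':f(B)\in\mathcal F\}$. Suppose that for every $r$ there is $A_r\in\mathcal F$ such that*

* *$f$ maps $X'\setminus f^{-1}A_r$ bijectively onto $X\setminus A_r$, and*
* *$d(x,y)=d(fx,fy)$ whenever $x,y\notin f^{-1}A_r$ and $d(fx,fy)\le r$.*

*Then $f_*\colon O_*(X',\mathcal F')\to O_*(X,\mathcal F)$ is an isomorphism.*

*Proof.* Fix $d$. The map $f$ takes $Z_d(X'\setminus f^{-1}A_d)$ bijectively onto $Z_d(X\setminus A_d)$, and takes no other point there. Choose $V=V_f$ with $v_z=1$ at these points. For $A_d\subset A\in\mathcal F$, put $q_A=\chi_{X\setminus A}$ and $q'_A=\chi_{X'\setminus f^{-1}A}$. Then $q_AV=Vq'_A$ is a partial isometry with initial projection $q'_A$ and final projection $q_A$.

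Since $1-q_A\le\chi_{N_dA}$, we have $a-q_Aaq_A\in I_d(\mathcal F)$ for all $a\in L_d(X)$. Also $\lim_A\|q_Abq_A\|=0$ for $b\in I_d(\mathcal F)$. So the norm of $a$ modulo $I_d(\mathcal F)$ is $\lim_A\|q_Aaq_A\|$. The same holds on $X'$. Hence conjugation by $V$ is isometric on the quotient algebras.

Let $a$ be one of the functions defining $L_d(X)$, with propagation at most $r$. Take $A=A_d\cup A_{r+2d}$. Wasserstein distances at most $r$ involve only vertex distances at most $r+2d$. They are therefore preserved on lifting from $X\setminus A$ to $X'$. So $V^*q_Aaq_AV$ belongs to $L_d(X')$, and its image is $q_Aaq_A$. The map of quotients has dense range, and hence is an isomorphism. ∎

Call $X$ *flasque* if there is a $1$-Lipschitz coarse map $\phi\colon X\to X$, close to the identity, such that each finite set meets only finitely many of the sets $\phi^j(X)$.

**Lemma 2.2.** *For all spaces, coarse homotopy equivalences induce isomorphisms on $O_*$, and close maps induce equal maps. In particular $O_*(\langle A\rangle)=O_*(A)$. If $X$ is flasque, then $O_*(X)=0$.*

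*Proof.* For ordinary spaces, the first assertion follows from (2.1) and the five lemma.

In general, write $X=\bigsqcup_{i\ge1}X_i$ with each $X_i$ ordinary, and choose $x_i\in X_i$. Define an ordinary space $X^\circ$ by setting
$$d(x,y)=d(x,x_i)+i+j+d(x_j,y)\qquad(x\in X_i,\ y\in X_j,\ i\ne j).$$
For each $r$, this creates only finitely many new pairs at distance at most $r$. So coarse maps and coarse homotopies remain such after this change. Moreover, Lemma 2.1 applies to $X\to X^\circ$ and the family of finite sets. Since $O_*$ vanishes on finite spaces, $O_*(X)\cong O_*(X^\circ)$ naturally. This proves the first assertion.

The two inclusions $X\to X\times\{0,1\}$ both induce the inverse of the map induced by the projection. This gives the assertion about close maps.

Suppose $X$ is flasque. Choose isometries $w_j$ of $\mathcal H$ with orthogonal ranges. Then
$$\Sigma(a)=\sum_{j\ge0}w_jV_\phi^j\,a\,V_\phi^{*j}w_j^*$$
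is an endomorphism of $L_d(X)$, and $\Sigma_*=\mathrm{id}+\Sigma_*\phi_*$. Any class $u$ satisfies $\phi_*u=u$ after increasing $d$, and then $u=0$. ∎

## 3. Products with finite-dimensional cones

For a fixed space $Y$, write $E_*(X)=O_*(X\times Y)$. A big family on $X$ determines the big family of subsets of $X\times Y$ that project into it. With this convention, the exact sequence of a pair, (2.2), and Lemmas 2.1 and 2.2 all hold for $E_*$.

**Proposition 3.1.** *If $E_*(D)=0$, then $E_*(Z)=0$ for every subset $Z\subset\mathbb Z^N$.*

*Proof.* Use the $\ell^\infty$ metric on $\mathbb Z^N$. For $D'\subset D$, the group $E_*(D')$ is a direct summand of $E_*(D)$, so it vanishes. In particular $E_*(\mathrm{pt})=0$. Half-spaces are flasque, so (2.2) and induction give $E_*(\mathbb Z^N)=0$.

A *box* is a nonempty product of finite integer intervals. A countable separated union of boxes is coarsely homotopy equivalent to a subset of $D$: decrease every coordinate at unit speed until it reaches its minimum in the box. Hence
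$$E_*\text{ vanishes on countable separated unions of boxes.}\tag{3.1}$$

We may assume $\emptyset\ne Z\ne\mathbb Z^N$. Take the Whitney decomposition of $\mathbb Z^N\setminus Z$. It consists of the maximal dyadic cubes
$$Q=(2^mv+[0,2^m)^N)\cap\mathbb Z^N\qquad(m\ge0,\ v\in\mathbb Z^N)$$
whose side $\ell(Q)=2^m$ is at most $d(Q,Z)$. By maximality,
$$\ell(Q)\le d(x,Z)<4\ell(Q)\qquad(x\in Q).\tag{3.2}$$

Call distinct cubes $Q,Q'$ adjacent if $d(Q,Q')\le\frac12\max(\ell(Q),\ell(Q'))$. By (3.2), the sides of adjacent cubes differ by a factor less than $8$. So the adjacency graph has bounded degree, and we can colour the cubes with finitely many colours so that adjacent cubes have different colours.

Let $U_j$ be the union of the cubes of colour $j$, and put $\mathcal F_j=\langle U_j\cup Z\rangle$. Call a big family $\mathcal F$ containing $Z$ *good* if $E_*(Z)\to E_*(\mathcal F)$ is an isomorphism. We claim that $\bigcap_{j\in J}\mathcal F_j$ is good for every nonempty set $J$ of colours.

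The sets
$$X_R=N_R(Z)\cup\bigcap_{j\in J}N_R(U_j),\qquad R\in\mathbb N,$$
are cofinal in this family. Fix $R$. For each choice $\sigma=(Q_j)_{j\in J}$ of one cube of each colour in $J$, put $B_\sigma=\bigcap_jN_R(Q_j)$. This set is empty or a box. The natural map $f\colon X'=\bigsqcup_\sigma B_\sigma\to X_R$ is $1$-Lipschitz and finite-to-one.

Suppose $x\in B_\sigma$ and $x'\in B_{\sigma'}$, with $\sigma\ne\sigma'$ and $d(x,x')\le r$. For some $j$, the cubes $Q_j$ and $Q'_j$ are distinct and at distance at most $r+2R$. They are not adjacent, so $\ell(Q_j)<2(r+2R)$. Hence $d(x,Z)\le R+8(r+2R)$. Thus Lemma 2.1 applies to $f$ and the family $\mathcal F=\langle Z\rangle$ on $X_R$.

By (3.2), a box $B_\sigma$ that meets $N_s(Z)$ lies in $N_{4s+5R}(Z)$. So unions of whole boxes are cofinal in $\mathcal F'$. By (3.1), $E_*(X')=E_*(\mathcal F')=0$. Therefore $E_*(X_R,\langle Z\rangle)=0$, which proves the claim.

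By (2.2), if $\mathcal F$, $\mathcal G$ and $\mathcal F\cap\mathcal G$ are good, then so is $\mathcal F\vee\mathcal G$. Big families form a distributive lattice, so induction on the number of families shows that $\bigvee_j\mathcal F_j$ is good. This family contains $\mathbb Z^N$. Hence $E_*(Z)\cong E_*(\mathbb Z^N)=0$. ∎

**Corollary 3.2.** *Let $X$ be a proper geodesic space that is Gromov hyperbolic or CAT(0), with boundary of finite covering dimension. If $O_*(D\times Y)=0$, then $O_*(X\times Y)=0$.*

*Proof.* The space $X$ is coarsely homotopy equivalent to the open cone over $\partial X$. The coarse homotopy type of this cone does not depend on the compatible metric chosen on $\partial X$. For both facts, see [HR] and [FO3, Theorem 1.1 and §2.3].

By the Menger–Nöbeling theorem, $\partial X$ embeds in a sphere $S^{N-1}$. The resulting cone in $\mathbb R^N$ is coarsely equivalent to a subset of $\mathbb Z^N$. Apply Lemma 2.2 and Proposition 3.1. ∎

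**Lemma 3.3.** *An ordinary space $Y$ of bounded geometry is stable if and only if $O_*(D\times Y)=0$. In that case $Y$ satisfies CBC.*

*Proof.* If $E_*(D)=0$, then $E_*(\mathrm{pt})=0$, and $E_*(F_2)=0$ by Corollary 3.2.

Conversely, suppose $E_*(F_2)=0$. Let $a,b$ be free generators, and put $C=\{a^ib^j:i,j\ge0\}$. Write each reduced word as $a^ib^ju$, where $a^ib^j$ is its longest prefix in $C$, and send it to $a^ib^{j+|u|}$. This is a coarse retraction $F_2\to C$, so $E_*(C)=0$.

The ray $A=\{a^i:i\ge0\}$ is flasque, so $E_*(C,\langle A\rangle)=0$. Apply Lemma 2.1 to the map $D\times\mathbb N\to C$ given by $(i,j)\mapsto a^ib^j$. We get $E_*(D\times\mathbb N,\langle D\times\{0\}\rangle)=0$. Since $D\times\mathbb N$ is flasque, $E_*(D)=0$. ∎

## 4. Proofs of Theorems A and B

As in [FO1, FO2], we use the cusped space of Groves and Manning [GM]. Those two papers remove its horoballs one at a time. Lemma 2.1 lets us remove them all at once.

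Choose a finite generating set of $G$ containing generating sets of the $P_i$. The horoball $\operatorname{Hor}(gP_i)$ is the graph with vertex set $gP_i\times\mathbb N$ and the following edges:

* from $(x,m)$ to $(x,m+1)$;
* from $(x,m)$ to $(y,m)$ whenever $0<|x^{-1}y|_{P_i}\le2^m$.

The cusped space $X$ is obtained by attaching all horoballs to the Cayley graph along level $0$. It is a locally finite graph with a $G$-action. It is hyperbolic, and each horoball has a single point at infinity [GM].

The next lemma is known (compare [Da]). We include a short proof.

**Lemma 4.1.** *The boundary $\partial X$ has finite covering dimension.*

*Proof.* Choose a spanning tree $T$ of $X$ in which all paths from the identity are geodesics of $X$. Its boundary is compact and zero-dimensional, and the natural map $\partial T\to\partial X$ is a continuous surjection.

There is a constant $C$ such that geodesic rays from the identity with the same endpoint are $C$-close at all times. Let $m$ be the number of vertices in a $C$-ball of $X$ centred in $G$.

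Let $W\subset\partial X$ be the complement of the countable set of horoball points. A ray to $\xi\in W$ visits $G$ at arbitrarily large times. At each such time, all rays to $\xi$ lie in a set of $m$ vertices. Distinct rays of $T$ eventually differ at every time, so $\xi$ has at most $m$ preimages.

By Hurewicz's theorem on closed maps with fibres of size at most $m$, we have $\dim W\le m-1$. Adding a countable set raises the dimension by at most one. See [En] for both results. ∎

**Theorem 4.2.** *For every space $Y$ with $O_*(D\times Y)=0$,*
$$O_*(G\times Y)\cong\bigoplus_{i=1}^kO_*(D\times P_i\times Y).$$

*Proof.* Let $X'$ be the separated union of all horoballs. The natural map $f\colon X'\to X$ is $1$-Lipschitz and finite-to-one. A path of length at most $r$ starting at a level greater than $r$ stays in one horoball. So Lemma 2.1 applies with $\mathcal F=\langle G\rangle$ and $A_r=N_r(G)$.

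We have $E_*(X)=0$ by Corollary 3.2 and Lemma 4.1. The upward shift shows that $X'$ is flasque, so $E_*(X')=0$. Therefore
$$E_*(\mathcal F')\cong E_{*+1}(X',\mathcal F')\cong E_{*+1}(X,\mathcal F)\cong E_*(\mathcal F).$$

The metrics that $X$ induces on $G$, and that $\operatorname{Hor}(P_i)$ induces on $P_i$, are proper and left invariant. They are thus coarsely equivalent to word metrics. So $E_*(\mathcal F)=E_*(G)$.

The family $\mathcal F'$ is generated by level $0$ of $X'$. Each $P_i$ has infinite index, so this level is coarsely equivalent to $\bigsqcup_{i=1}^kD\times P_i$. The formula follows. ∎

*Proof of Theorem A.* Theorem 4.2 and Lemma 3.3 show that (1) and (3) are equivalent. Since $D\times D\cong D$, Theorem 4.2 also applies with $D\times Y$ in place of $Y$. This shows that (2) and (3) are equivalent. ∎

*Proof of Theorem B.* Let $\mathcal B_0$ consist of the finite products of members of $\mathcal B$, including the trivial group. Let $\mathcal B_{n+1}$ consist of the groups
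$$G^1\times\dots\times G^m\times Y,$$
where $m\ge0$, $Y\in\mathcal B_n$, and each $G^j$ is hyperbolic relative to members of $\mathcal B_n$. Each $\mathcal B_n$ is closed under products, and their union is $\widehat{\mathcal B}$.

Assume that all members of $\mathcal B_n$ are stable. We show that the displayed group is stable by induction on $m$, for all $Y$ simultaneously. Put $Y'=G^1\times\dots\times G^{m-1}\times Y$, which is stable by induction. If $P$ is a peripheral subgroup of $G^m$, then $P\times Y\in\mathcal B_n$, so $P\times Y'$ is also stable by induction. By Theorem A, $G^m\times Y'$ is stable.

It remains to check the two choices of $\mathcal B$. If $Y$ is a product of groups that coarsely embed in Hilbert space, then $Y\times F_2$ also embeds. So $Y$ is stable by Yu's theorem [Y2]. A proper cocompact CAT(0) space has finite-dimensional boundary [Sw]. Corollary 3.2, applied to $D\times Y$, then shows that taking a product with a CAT(0) group preserves stability.

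Finally, the class of groups satisfying Zhang's conjecture is closed under products, contains $F_2$, and consists of groups satisfying CBC [Zh, Theorem 1.3 and Proposition 5.13]. So all its members are stable. ∎

## 5. Proof of Theorem C

Higson, Lafforgue and Skandalis [HLS] and Willett and Yu [WY] detect the ghost projection of an expander by comparing traces on the graphs with traces on their covers. To do this inside a group, we extend the flat bundle defined by the cover to an almost flat bundle that is trivial far from the graph. We then take a relative index, in the spirit of Gromov and Lawson. The main step is to prove that this index is defined on the reduced Roe algebra.

### 5.1. Geometry

Let $X$ be the vertex set of the Cayley graph, let $q$ be its degree, and let $(\Theta_n)$ be the expander.

There are positive integers $R_n,\delta_n$ with $\delta_n/R_n\to0$ such that
$$d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}+2\delta_n\tag{5.1}$$
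for all quadruples of diameter at most $20R_n$. To see this, let $(R_n)$ be integer scaling constants of an asymptotic cone that is a tree, and let $\delta_n$ be the least positive integer that works. By homogeneity, extremal quadruples may be assumed to contain the identity. They then define a quadruple in the tree, so $\delta_n/R_n\to0$ along the ultrafilter. Now pass to a subsequence.

After passing to a subsequence of the graphs and translating them, we may also assume that $\operatorname{girth}\Theta_n\ge10R_n$ and that the sets $N_{4R_n}(\Theta_n)$ are pairwise disjoint.

We usually omit the index $n$. Put $h(x)=d(x,\Theta)$, and choose a nearest point $\bar x\in\Theta$ for each $x\in X$.

**Lemma 5.1.** *If $h(x),h(y)\le5R$ and $d(x,y)\le R$, then*
$$d(\bar x,\bar y)\le12\delta+\max\{0,\ d(x,y)-h(x)-h(y)\}.$$

*Proof.* Put $\ell=d(\bar x,\bar y)$, so that $\ell\le11R$. We may assume $\ell>12\delta$. Since $\Theta$ is isometrically embedded, there is $z\in\Theta$ with $d(\bar x,z)=3\delta$ and $d(z,\bar y)=\ell-3\delta$. By (5.1),
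$$h(x)+\ell\le d(x,z)+\ell\le\max\{h(x)+\ell-3\delta,\ d(x,\bar y)+3\delta\}+2\delta.$$
Hence $d(x,\bar y)\ge h(x)+\ell-5\delta$. Likewise $d(y,\bar x)\ge h(y)+\ell-5\delta$. Adding these and applying (5.1) again gives
$$h(x)+h(y)+2\ell-10\delta\le\max\{h(x)+h(y),\ d(x,y)+\ell\}+2\delta.$$
Since $\ell>12\delta$, the maximum is the second term. The lemma follows. ∎

### 5.2. A localization inequality

We repeatedly use the Schur bound: an operator matrix with entries of norm at most $b$, and at most $M$ nonzero entries in each row and column, has norm at most $Mb$. The next lemma is the usual argument that property A localizes operator norms.

**Lemma 5.2.** *Let $S=(S_{xy})_{x,y\in I}$ be such a matrix. Let $\eta_x$, for $x\in I$, be probability measures on a countable set $J$, with $\|\eta_x-\eta_y\|_1\le\varepsilon$ whenever $S_{xy}\ne0$. Let $S_j$ be the compression of $S$ to $I_j=\{x:\eta_x(j)>0\}$. Then*
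$$\|S\|\le\sup_j\|S_j\|+Mb\varepsilon.$$

*Proof.* Let $\phi_j$ be multiplication by $x\mapsto\eta_x(j)^{1/2}$. Since $\sum_j\phi_j^2=1$, the operator $\sum_j\phi_jS\phi_j$ has norm at most $\sup_j\|S_j\|$. Its entries are $S_{xy}\sum_j\sqrt{\eta_x(j)\eta_y(j)}$. When $S_{xy}\ne0$, the last sum lies in $[1-\varepsilon,1]$. Apply the Schur bound to the difference from $S$. ∎

### 5.3. Twisting operators

Let $\mathbb F$ be the free group on the edges of $\Theta$, where reversing an edge gives its inverse. Let $\lambda$ be its left regular representation and $\mathcal M$ its von Neumann algebra, with the normalized trace. For each oriented edge $e$, choose a self-adjoint $k_e\in\mathcal M$ with
$$\exp(ik_e)=\lambda(e),\qquad\|k_e\|\le\pi,\qquad k_{e^{-1}}=-k_e.$$

For $a,b\in\Theta$, choose a geodesic $e_1\cdots e_l$ in $\Theta$ from $a$ to $b$. Let $w(a,b)\in\mathbb F$ be the corresponding word, and put
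$$U_t(a,b)=\exp(itk_{e_1})\cdots\exp(itk_{e_l}),\qquad0\le t\le1.$$
Then $U_0(a,b)=1$ and $U_1(a,b)=\lambda(w(a,b))$. Also
$$\|U_t(a,b)-U_s(a,b)\|\le\pi|t-s|\,d(a,b).\tag{5.2}$$
A closed path shorter than the girth reduces to a point by cancelling backtracks. Therefore
$$U_t(a,b)U_t(b,c)=U_t(a,c)\quad\text{if }d(a,b)+d(b,c)+d(c,a)<10R.\tag{5.3}$$

Let $\theta\colon X\to[0,1]$ equal $1$ where $h\le2R$, equal $0$ where $h\ge3R$, and be linear in $h$ in between. It is $1/R$-Lipschitz.

Let $\mathbb C[X]$ be the $*$-algebra of bounded finite-propagation operators on $\ell^2(X,\mathcal H)$ with compact entries. Its closure is the Roe algebra $C^*X$. For $T\in\mathbb C[X]$ and $s\in[0,1]$, define
$$\Phi_n^s(T)_{xy}=T_{xy}\otimes U_{s\theta(x)}(\bar x,\bar y).$$
The difference $\Phi_n^s(T)-T\otimes1$ has finitely many nonzero entries. So it lies in the ideal
$$J_n=\mathcal K(\ell^2(X,\mathcal H))\otimes\mathcal M_n\quad\text{of}\quad B_n=B(\ell^2(X,\mathcal H))\otimes_{\min}\mathcal M_n,$$
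and it depends continuously on $s$. By the Schur bound, $\sup_{n,s}\|\Phi_n^s(T)\|<\infty$.

In the next two proofs, $r\in\mathbb N$ is a fixed bound for the propagations and $n$ is large. Put $L=r+12\delta$, so that $L/R\to0$. Lemma 5.1 gives
$$d(\bar x,\bar y)\le L\quad\text{whenever }h(x)\le4R\text{ and }d(x,y)\le r.\tag{5.4}$$
The constants $M$ and $b$ in each use of Lemma 5.2 are independent of $n$.

**Lemma 5.3.** *For $T,T'\in\mathbb C[X]$, uniformly in $s$,*
$$\|\Phi_n^s(T)\Phi_n^s(T')-\Phi_n^s(TT')\|\to0,\qquad\|\Phi_n^s(T)^*-\Phi_n^s(T^*)\|\to0.$$

*Proof.* Suppose $d(x,y),d(y,z)\le r$. We claim that
$$\bigl\|U_{s\theta(x)}(\bar x,\bar y)\,U_{s\theta(y)}(\bar y,\bar z)-U_{s\theta(x)}(\bar x,\bar z)\bigr\|\le\pi rL/R.$$
If $h(x)>3R+r$, all three unitaries equal $1$. Otherwise $h(x),h(y)\le4R$, and the claim follows from (5.2)–(5.4). The Schur bound now gives the first limit. The case $z=x$ gives the second. ∎

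**Proposition 5.4.** *For $T\in\mathbb C[X]$, we have $\limsup_n\|\Phi_n^1(T)\|\le\|T\|$.*

*Proof.* Put $S=\Phi_n^1(T)$. Piecewise linear functions of $h$ give a $1/R$-Lipschitz partition of unity subordinate to the three sets
$$\{h\ge3R\},\qquad\{R\le h\le4R\},\qquad\{h\le2R\}.$$
By Lemma 5.2, it suffices to bound the compression of $S$ to each of them by $\|T\|+o(1)$. On the first set $\theta=0$, so we get a compression of $T\otimes1$.

*The collar $I=\{R\le h\le4R\}$.* We adapt the averaging argument used to prove property A for hyperbolic groups. For $x\in I$ and $0\le m\le R$, put
$$\Pi_m(x)=\{\bar y:y\in X,\ d(x,y)\le m\}.$$
By Lemma 5.1, this set lies within $12\delta$ of $\bar x$. Hence $\log|\Pi_m(x)|\le12\delta\log(q+1)$. Let $\eta_x$ be the average, over the integers $r\le m\le R-r$, of the uniform probability measures on $\Pi_m(x)$.

Suppose $x,y\in I$ and $d(x,y)\le r$. Both $\Pi_m(x)$ and $\Pi_m(y)$ contain $\Pi_{m-r}(x)$ and lie in $\Pi_{m+r}(x)$. So their uniform measures differ in $\ell^1$ norm by at most
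$$2\left(1-\frac{|\Pi_{m-r}(x)|}{|\Pi_{m+r}(x)|}\right)\le2\log\frac{|\Pi_{m+r}(x)|}{|\Pi_{m-r}(x)|}.$$
The sum over $m$ telescopes, and we obtain
$$\|\eta_x-\eta_y\|_1\le\frac{48\,r\delta\log(q+1)}{R-2r+1}=o(1).$$

By Lemma 5.2, it remains to bound the compression to each $I_j$, for $j\in\Theta$. Every $x\in I_j$ satisfies $d(j,\bar x)\le12\delta$. Conjugate this compression by the diagonal unitary with entries $1\otimes U_{\theta(x)}(j,\bar x)$. By (5.3), its entries become
$$T_{xy}\otimes U_{\theta(x)}(j,\bar y)\,U_{\theta(y)}(j,\bar y)^*.$$
By (5.2), these differ from $T_{xy}\otimes1$ by at most $12\pi r\delta\|T\|/R$. So the compression has norm at most $\|T\|+o(1)$, uniformly in $j$.

*The core $I=\{h\le2R\}$.* Here $\theta=1$. View the compression of $S$ as a matrix indexed by $I\times\mathbb F$. Its entry at $((x,g),(y,g'))$ is $T_{xy}$ if $g=w(\bar x,\bar y)g'$, and is zero otherwise.

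Let $\widetilde\Theta$ be the covering graph with vertex set $\Theta\times\mathbb F$ in which $(a,eg)$ is joined to $(b,g)$ for each edge $e$ from $a$ to $b$. It is a forest with all degrees at least $3$. Choose an end of each component. Let $\eta_{(x,g)}$ be the uniform measure on the first $R$ vertices of the ray from $(\bar x,g)$ to the chosen end.

If the entry at $((x,g),(y,g'))$ is nonzero, then $(\bar x,g)$ and $(\bar y,g')$ are at distance at most $L$, by (5.4). Their measures therefore differ by at most $2L/R=o(1)$. So Lemma 5.2 reduces the problem to the compressions $S_j$, for $j\in\widetilde\Theta$.

For every index $(x,g)$ of $S_j$, the vertex $(\bar x,g)$ lies in the ball $B(j,R)$. By the girth assumption, the covering map is injective on $B(j,R+L)$. Thus $x$ determines $g$. Now let $(x,g)$ and $(y,g')$ be two indices of $S_j$ with $T_{xy}\ne0$. Both $(\bar x,g)$ and $(\bar x,w(\bar x,\bar y)g')$ lie in $B(j,R+L)$, so they are equal. The corresponding entry is therefore $T_{xy}$. Hence $S_j$ is unitarily equivalent to a compression of $T$, and $\|S_j\|\le\|T\|$. ∎

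### 5.4. The relative index

Put
$$C_n=\{(b,b')\in B_n\oplus B_n:b-b'\in J_n\}.$$
The extension $0\to J_n\oplus0\to C_n\to B_n\to0$ is split by the diagonal. So there is a homomorphism $\tau_n\colon K_0(C_n)\to\mathbb R$ that vanishes on diagonal classes and is the canonical trace on $K_0(J_n\oplus 0)$.

Let $Q=\prod_nC_n/\bigoplus_nC_n$. A projection over $Q$ lifts to a sequence of projections. Lifts of equivalent projections are equivalent for all large $n$. Hence the $\tau_n$ define a homomorphism
$$\tau\colon K_0(Q)\to\prod_n\mathbb R\Big/\bigoplus_n\mathbb R,$$
where the last direct sum consists of the finitely supported sequences.

By Lemma 5.3, the formula $\Psi(T)=(\Phi_n^1(T),T\otimes1)_n$ defines a $*$-homomorphism $\mathbb C[X]\to Q$. By Proposition 5.4, it extends to $C^*X$. Define $\operatorname{Ind}=\tau\circ\Psi_*$ on $K_0(C^*X)$.

**The index vanishes on the image of $\mu_X$.** Since $X$ has bounded geometry, $\mathbb C[X]$ has an enveloping $C^*$-algebra $C^*_{\max}X$, and $\mu_X$ factors through $K_0(C^*_{\max}X)\to K_0(C^*X)$ [GWY].

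By Lemma 5.3, the paths $s\mapsto(\Phi_n^s(T),T\otimes1)$ define a $*$-homomorphism from $\mathbb C[X]$ to
$$Q'=\prod_nC([0,1],C_n)\Big/\bigoplus_nC([0,1],C_n).$$
It extends to $C^*_{\max}X$ by the universal property. Projections over $Q'$ lift to sequences of paths of projections. So the evaluations at $s=0$ and $s=1$ give the same value of $\tau$ on $K_0(Q')$. At $s=0$ our homomorphism takes values in the diagonal, where $\tau$ vanishes. Thus $\operatorname{Ind}$ vanishes on the image of $K_0(C^*_{\max}X)$.

**The index of the ghost projection is nonzero.** Let $\Delta_m$ be the Laplacian of $\Theta_m$, and let $e_0$ be a rank-one projection on $\mathcal H$. Put
$$A=\bigoplus_m(1-\Delta_m)\otimes e_0\in\mathbb C[X],$$
extended by zero off the graphs $\Theta_m$.

We may assume that the expander constant satisfies $c\le3-2\sqrt2$. Choose a continuous function $\chi$ that vanishes on $(-\infty,1-c]$ and has $\chi(1)=1$. Then
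$$p=\chi(A)=\bigoplus_mp_m\in C^*X,$$
where $p_m$ is the rank-one projection onto the constant functions $\Theta_m\to e_0\mathcal H$.

The operator $\Phi_n^1(A)$ agrees with $A\otimes1$ on all blocks with $m\ne n$. Its $n$-th block is $(1-\widetilde\Delta_n)\otimes e_0$, where $\widetilde\Delta_n$ is the Laplacian of the forest $\widetilde\Theta_n$.

We have $\widetilde\Delta_n\ge3-2\sqrt2$. Indeed, orient each edge towards the chosen end, and apply $2|uv|\le\sqrt2|u|^2+|v|^2/\sqrt2$ to the values $u,v$ of $\xi$ at its tail and head. This gives
$$\langle\widetilde\Delta_n\xi,\xi\rangle\ge\sum_z\Bigl(\deg z-\sqrt2-\frac{\deg z-1}{\sqrt2}\Bigr)|\xi(z)|^2\ge(3-2\sqrt2)\|\xi\|^2.$$

So $\chi$ vanishes on the spectrum of the $n$-th block, and
$$\Psi(p)=\chi(\Psi(A))=\bigl((p-p_n)\otimes1,\ p\otimes1\bigr)_n.$$
Adding the orthogonal projection $(p_n\otimes1,0)$, which has trace $1$, makes the $n$-th term diagonal. Therefore
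$$\operatorname{Ind}[p]=(-1,-1,\dots).$$
This element has infinite order. So no nonzero multiple of $[p]$ lies in the image of $\mu_X$, and Theorem C is proved. ∎

## 6. Proof of Corollary D

**A recursively presented example.** The Ramanujan graphs of a fixed degree from [LPS] give a recursive large girth expander with diameters bounded by a constant times the girths. Choose a recursive subsequence whose girths satisfy $g_1\ge48$ and $g_{n+1}\ge(n+1)g_n$.

By [Os, Theorem 2.7, Remark 2.8 and §3], this sequence has a recursive graphical $C'(1/24)$ labelling over a finite alphabet. The resulting group $\Gamma$ is recursively presented, and the graphs embed isometrically in its Cayley graph.

A graphical $C'(1/6)$ group whose defining graphs have diameter $O(\text{girth})$ and satisfy $g_{n+1}/g_n\to\infty$ is lacunary hyperbolic [Gr, Proposition 5.6]. So Theorem C applies, and $O_*(\Gamma)\ne0$.

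**A finitely presented example.** By Higman's theorem [Hi], $\Gamma$ embeds in a finitely presented group $K$. Let $K'$ be a second copy of $K$. The double $\Lambda=K*_\Gamma K'$ is finitely presented, because $\Gamma$ is finitely generated.

Let $A\subset\Lambda$ consist of $\Gamma$ and the elements whose reduced form begins in $K\setminus\Gamma$. Define $A'$ in the same way using $K'$. Then $\Lambda=A\cup A'$ and $A\cap A'=\Gamma$. For a generating set contained in $K\cup K'$, no edge of the Cayley graph joins $A\setminus\Gamma$ to $A'\setminus\Gamma$. So $\langle A\rangle\cap\langle A'\rangle=\langle\Gamma\rangle$, and (2.2) gives an exact sequence
$$O_{*+1}(\Lambda)\to O_*(\Gamma)\to O_*(A)\oplus O_*(A').$$

The second map factors through $O_*(K)\oplus O_*(K')$. Since $O_*(\Gamma)\ne0$, at least one of $K$ and $\Lambda$ fails CBC, and hence is not stable. The free product $K*\Lambda$ is finitely presented and hyperbolic relative to $\{K,\Lambda\}$. By Theorem A, it fails CBC. ∎

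**Remark.** The preprint [AF] constructs lacunary hyperbolic groups that contain regular large girth expanders isometrically and satisfy the ordinary Baum–Connes conjecture. Together with Theorem C, that result shows that the Baum–Connes conjecture for a group does not imply CBC for it.
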